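\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\arc}{arc}

\title{Compositions of random transpositions on a graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Compose random transpositions along the edges of a connected graph with $n$ vertices which is regular or has bounded degrees. We prove that the number of transpositions needed to randomize the cycle structure, from the worst starting permutation, is the maximal commute time of the graph, up to a power of $\log n$. After that many transpositions, the permutation induced on any $\log n$ vertices is nearly uniform, and the normalized cycle lengths converge to the Poisson--Dirichlet distribution $PD(1)$. No symmetry, expansion or growth condition is imposed on the graph.
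\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected simple graph with $n$ vertices and maximal degree $\Delta$. Place a particle on each vertex. Let each edge ring at the times of an independent Poisson process of rate $1/\Delta$, and exchange the particles at its ends whenever it rings. Write $\pi_t(x)$ for the position at time $t$ of the particle that started at $x$. This is the interchange process: $\pi_t$ is a composition of a Poisson number of independent transpositions along uniformly chosen edges. How long does it take before the cycles of $\pi_t$ resemble those of a uniform permutation?

On the complete graph, the whole permutation mixes at a time of order $\log n$ \cite{DS}. Schramm \cite{Sch} showed that the long cycles need only a bounded time: as soon as the edges that have rung form a giant component, the cycle lengths divided by its size converge to $PD(1)$. He went on to ask what happens on other finite graphs. He also asked whether, on an infinite graph of bounded degree, the appearance of infinite cycles in this model of T\'oth \cite{Toth} is decided by the transience of simple random walk.

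On a finite graph, the counterpart of transience is small effective resistance. Put
\[
\cE(f):=\Delta^{-1}\sum_{uv\in E}\bigl(f(u)-f(v)\bigr)^2,
\qquad
R(x,y):=\max_f\frac{(f(x)-f(y))^2}{\cE(f)},
\]
and let $R:=\max_{x,y}R(x,y)$. Then $1\le R\le n^2$. The expected number of transpositions made by time $R$ is half the maximal commute time of simple random walk on $G$. We will show that $R$ is the time scale on which the cycles become random.

For a permutation $\rho$ of $V$ and a nonempty set $A\subset V$, the {\bf induced permutation} $\rho_A$ sends $a\in A$ to the first point of $A$ in the sequence $\rho(a),\rho^2(a),\dots$. It records which points of $A$ share a cycle, and in what order. If $\rho$ is uniform, then so is $\rho_A$.

\begin{theorem}\label{t.main}
There is an absolute constant $C$ such that the following holds. Suppose that $n\ge C$, that the maximal degree of $G$ is at most $\log n$ times its minimal degree, and that
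\[
\beta\ge R\,(\log n)^C .
\]
Then for every permutation $\sigma$ of $V$ and every nonempty $A\subset V$ with $|A|\le\log n$, the law of $(\sigma\circ\pi_\beta)_A$ is within total variation distance $1/\log n$ of the uniform law on permutations of $A$.
\end{theorem}

The degree condition covers all regular graphs and all graphs of bounded degree. Taking $|A|=2$, we see that any two given vertices lie in the same cycle with probability $1/2+o(1)$. Taking $A$ at random gives the analogue of Schramm's theorem. Recall that $PD(1)$ is the limit law of the cycle lengths of a uniform permutation of $n$ points, sorted in decreasing order and divided by $n$.

\begin{corollary}\label{c.PD}
Along any sequence of graphs, times and permutations as in Theorem~\ref{t.main}, with $n\to\infty$, the sorted cycle lengths of $\sigma\circ\pi_\beta$, divided by $n$, converge in law to $PD(1)$.
\end{corollary}

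Apart from the power of $\log n$, Theorem~\ref{t.main} cannot be improved on any graph.

\begin{theorem}\label{t.lower}
Let $G$ be any connected graph, let $x\ne y$ be vertices, and let $\beta>0$. There is a permutation $\sigma$ such that
\[
\P\bigl[x\text{ and }y\text{ lie in the same cycle of }\sigma\circ\pi_\beta\bigr]\le 6\sqrt{\beta/R(x,y)} .
\]
\end{theorem}

Thus the time at which all the induced permutations in Theorem~\ref{t.main} come within distance $1/4$ of uniform, for every $\sigma$, lies between $R/600$ and $R(\log n)^C$. This can be far earlier than the time at which even one particle mixes. On the torus $(\mathbb Z/L\mathbb Z)^d$ with $d\ge2$ we have $R=O(\log n)$, so a power of $\log L$ suffices, whereas a particle needs time $L^2$. On the cycle of length $n$, the two times are roughly $n$ and $n^2$.

\medskip

The earlier results that apply to general finite graphs are due to Alon and Kozma \cite{AK1,AK2}; see also Hermon and Salez \cite{HS}. They use representation theory to produce macroscopic cycles, at times at least of the order of the relaxation time of one particle. The resistance $R$ is never more than twice the relaxation time, and is polynomially smaller in the examples above.

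Other work concerns particular graphs. Long or macroscopic cycles are known on the hypercube \cite{KMU}, on the Hamming graph \cite{AKM} and on sparse random graphs \cite{Pou,Kli}. Elboim and Sly \cite{ES} proved that $\mathbb Z^d$ has infinite cycles at large times when $d\ge5$, and they have announced the $PD(1)$ limit on tori in those dimensions \cite{ES2}. These results have no logarithmic loss, and Theorem~\ref{t.main} does not supersede them. Because of that loss, we also do not settle Schramm's question about infinite graphs. Nor do we know whether Theorem~\ref{t.lower} holds with $\sigma$ equal to the identity.

\medskip

Here is the plan of the proof of Theorem~\ref{t.main}. Mark a set $S$ of vertices, and regard the particles on cycles that miss $S$ as moving obstacles. Given the obstacles, the next marked vertex on a cycle has the hitting distribution of a Markov chain that avoids them. If the obstacles slow this chain by only a power of $\log n$, then the resistance bound makes the hitting distribution nearly uniform. In Section~\ref{s.obst} we show that they can do no more harm than this, unless they contain one of a small family of clusters. In Section~\ref{s.arcs} we rule out these clusters by examining the first one to appear as the marks are removed. This controls a few steps of $\rho_S$, and Section~\ref{s.conc} passes from a few steps to a whole induced permutation. Theorem~\ref{t.lower} is proved separately in Section~\ref{s.trap}.

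The hitting formula is the ``next-pin'' formula of \cite{OAI}, where it is used to prove spontaneous magnetization on $\mathbb Z^d$, $d\ge 3$, for the model in which every cycle has weight $2$. It rests on the fact that minors commute with expectation for the interchange process; compare \cite{AK1}, and see \cite{Chan} for a related identity for rotor walks. From \cite{OAI} we also take the idea of testing a set of obstacles by marking it. The argument there is closed using stable polynomials, which are tied to the weight $2$, and the geometry of $\mathbb Z^d$. We use neither.

\subsection*{Notations}

We assume throughout that $n$ is large. The symbol $\ell^{O(1)}$ stands for a quantity bounded by a power of $\ell$ with an absolute exponent.

\medskip
\begin{center}
\begin{tabular}{ll}
$\ell$, $k$ & $\log n$ and $\lceil\log n\rceil$\\
$\osc f$ & $\max f-\min f$\\
$\tau$, $\gamma$ & window length and exponent (Lemma~\ref{l.trans})\\
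$D(u,t)$, $D(N)$ & dissipation of a caloric function (Section~\ref{s.obst})\\
$w_I(T)$, $\|X\|_I$ & weights of clusters (Lemma~\ref{l.trans})\\
$K$, $\eps$, $J$ & parameters fixed in \eqref{e.par}\\
$\rho$ & $\sigma\circ\pi_\beta$\\
$\arc_S(a)$ & the part of a cycle from $a$ up to the next point of $S$\\
$H(S)$ & the union of the cycles that miss $S$\\
$X(S,B)$ & $H(S)$ together with the arcs starting in $B$
\end{tabular}
\end{center}

\section{Obstacles}\label{s.obst}

In this section we fix the trajectories of a set $X$ of particles and study the averaging performed by the others. The degree condition of Theorem~\ref{t.main} is in force, so every particle jumps at a rate between $1/\ell$ and $1$.

A {\bf window} is a time interval $I=[s,s+\tau]$, where $\tau$ will be chosen below. A vertex is {\bf free} at time $t$ if no particle of $X$ occupies it. We imagine a {\bf slot} at every free vertex. A slot stays where it is until a particle of $X$ jumps onto its vertex, and then it moves to the vertex just vacated.

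The trajectories of $X$ determine, and are determined by, the rings of edges meeting an occupied vertex. Given these trajectories, the rings of edges with two free ends still form a Poisson process. Consequently, the conditional expectation $h(u,t)$ of any function of the future position of the particle now at the free vertex $u$ is continuous along slots and satisfies
\[
\partial_t h(u,t)=\Delta^{-1}\sum_{v\sim u,\ v\text{ free}}\bigl(h(u,t)-h(v,t)\bigr).
\]
We call any such solution {\bf caloric}. For free $u$ put
\[
D(u,t):=\Delta^{-1}\sum_{v\sim u,\ v\text{ free}}\bigl(h(u,t)-h(v,t)\bigr)^2,
\]
and set $D(u,t):=0$ otherwise. For $N\subset V$ let $D(N):=\int_I\sum_{u\in N}D(u,t)\,dt$. Summing over the free vertices, we have
\begin{equation}\label{e.diss}
\frac{d}{dt}\sum_u h(u,t)=0,\qquad \frac d{dt}\sum_u h(u,t)^2=\sum_u D(u,t).
\end{equation}
Earlier values of $h$ are averages of later ones, so $\osc h(\cdot,t)$ is nondecreasing in $t$. By Cauchy--Schwarz, $|\partial_t h(u,t)|^2\le D(u,t)$. Hence
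\begin{equation}\label{e.drift}
\text{along a slot that stays in $N$ during $I$, $h$ varies by at most }\sqrt{\tau D(N)} .
\end{equation}

When the degrees are small, we will need a time at which a given group of obstacles has dispersed. Let $\eta:=1/(20k)$.

\begin{lemma}\label{l.sep}
Suppose that $\Delta\le\ell^8$. There is a $\tau$ with $\ell^5\le\tau\le\ell^{O(1)}$ such that the following holds with probability at least $1-n^{-11}$. For every set $Y$ of at most $k$ particles there is an interval $[t_0,t_1]\subset I$ such that
\begin{enumerate}
\item[(i)] the particles of $Y$ are at mutual distance at least $3$ throughout $[t_0,t_1]$;
\item[(ii)] each of them makes its first jump after $t_0$ during $[t_0+\eta,t_1-\eta]$, and does not jump again within time $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first recall a bound on the transition probabilities $p_t$ of one particle. Let $f=p_t(x,\cdot)$ and $m=\max f\ge\|f\|_2^2$. If $m>2/n$, then $f$ drops to $m/2$ within distance $2/m$ of its maximum, and so $\cE(f)\ge m^3/(8\Delta)$. Since $\frac d{dt}\|f\|_2^2=-2\cE(f)$, we get $\|f\|_2^2\le\max\{2/n,\sqrt{2\Delta/t}\}$. Therefore
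\[
p_t(x,y)\le 2/n+2\sqrt{\Delta/t}.
\]

Consider two particles with arbitrary starting positions, and let $q(u)$ be the probability that one of them is at $u$ at time $t$. By negative correlation for symmetric exclusion \cite[Proposition~VIII.1.7]{Lig}, the probability that they occupy $\{u,v\}$ is at most $q(u)q(v)$. So the probability that they are within distance $2$ at time $t$ is at most $8\Delta^2(1/n+\sqrt{\Delta/t})$.

Fix $Y$. A {\bf trial} consists of waiting for a time $t_*$ and then testing the next interval of length $10k\ell+1$. If two particles come within distance $2$, then with probability at least $e^{-2}$ both stay put for one more unit of time. Hence (i) fails with probability at most
\[
O(k^3\ell\Delta^2)\bigl(1/n+\sqrt{\Delta/t_*}\bigr),
\]
which is less than $1/4$ for a suitable $t_*=\ell^{O(1)}$. Condition (ii) fails with probability at most $k(2\eta+e^{-10k})<1/4$. Thus each trial succeeds with probability at least $1/2$, whatever the past. Choose $\tau$ to accommodate $k^3$ trials. The probability that all of them fail for some $Y$ is at most $(n+1)^k2^{-k^3}$.
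\end{proof}

Given an exponent $\gamma$, say that $X$ is {\bf transparent} in $I$ if every caloric function satisfies
\begin{equation}\label{e.trans}
\bigl(\osc h(\cdot,s)\bigr)^2\le \ell^{\gamma}\,R\,D(V).
\end{equation}
This is a property of the trajectories of $X$. The next lemma says that it can fail only if $X$ contains some set from a small weighted family.

\begin{lemma}\label{l.trans}
There are an absolute constant $\gamma\ge2$ and a window length $\tau\in[1,\ell^\gamma]$ with the following property. For each window $I$ there are an event $\cR_I$ and weights $w_I(T)\ge0$ on the $k$-element sets $T$ of particles such that
\[
\P[\cR_I]\ge1-n^{-10},\qquad \sum_T w_I(T)\le n\,\ell^{\gamma k},
\]
and such that on $\cR_I$ every set $X$ with
\[
\|X\|_I:=\sum_{T\subset X}w_I(T)<1
\]
is transparent in $I$. If particles are named by their positions at the start of $I$, then $\cR_I$ and $w_I$ are determined by the rings in $I$.
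\end{lemma}

Before the proof, here is the reason to expect this. At any instant, a single obstacle may disconnect $G$, as it does when $G$ is a path. But when the obstacle jumps, a slot passes through it and carries the value of $h$ to the other side. So an obstacle that is far from the others blocks nothing for long. The weights will exclude large groups of obstacles, and Lemma~\ref{l.sep} disperses the small ones. When the degrees are large there is a simpler argument, since every vertex has many neighbors that are never disturbed.

\begin{proof}
We take $w_I=0$ off $\cR_I$. In both cases below $\tau\ge\ell^5$, and $\cR_I$ includes the requirement that each particle jumps at most $3\tau$ times in $I$ and each vertex meets at most $3\tau$ rings. This fails with probability at most $2ne^{-\tau}$.

\medskip\noindent{\bf Case 1: $\Delta\le\ell^8$.}
Take $\tau$ from Lemma~\ref{l.sep}, and include the event of that lemma in $\cR_I$. The {\bf range} of a particle is the set of vertices it visits in $I$. Two particles are {\bf close} if their ranges are within distance $3$. Each particle is close to at most $\ell^{O(1)}$ others. Let $w_I(T)=1$ if $T$ is connected under this relation, and $w_I(T)=0$ otherwise. The number of connected $k$-element sets is at most $n\,(\ell^{O(1)})^k$, as required.

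Suppose that $\|X\|_I<1$. Then each component $Y$ of $X$ has fewer than $k$ particles. Let $N=N(Y)$ be the set of vertices within distance $1$ of their ranges. This set is connected and has size $\ell^{O(1)}$. The sets $N(Y)$ of different components are disjoint. No particle of $X\setminus Y$ visits $N$, and a slot that starts in $N$ stays there.

Call two slots {\bf linked} if they sit at adjacent vertices of $N$ throughout some time interval of length $\eta$. We claim that the slots in $N$ are connected by links. Let $[t_0,t_1]$ be the interval that Lemma~\ref{l.sep} provides for $Y$. By (ii), slots that are adjacent at time $t_0$ are linked. Now consider a particle of $Y$ at a vertex $u$ at time $t_0$, and suppose that it first jumps to $v$, at time $t$. By (i), no other particle of $Y$ visits a neighbor of $u$ during $[t_0,t+\eta]$. The slot from $v$ therefore sits at $u$ during $[t,t+\eta]$, and is linked to each of the other slots that surrounded $u$ at time $t_0$. Since $N$ is connected and the particles of $Y$ are not adjacent at time $t_0$, the claim follows.

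If two slots are linked, then at some moment their values differ by at most $\sqrt{\Delta D(N)/\eta}$. Together with \eqref{e.drift}, this shows that any two values taken by $h$ on $N\times I$ differ by at most $\ell^{O(1)}\sqrt{D(N)}$.

Extend $h(\cdot,s)$ to a function $f$ on $V$, by giving each occupied vertex a value that $h$ takes on the set $N$ containing it. If an edge meets the range of a particle of $X$, then both its ends lie in one set $N$. The edges of this kind in $N$ contribute at most $\ell^{O(1)}D(N)$ to $\cE(f)$. Any other edge $uv$ has two slots that never move, so \eqref{e.drift} gives
\[
\bigl(f(u)-f(v)\bigr)^2\le 3\bigl(\tau D(\{u\})+\tau D(\{v\})+\Delta D(\{u\})/\tau\bigr).
\]
Thus $\cE(f)\le\ell^{O(1)}D(V)$. Since $(\osc f)^2\le R\,\cE(f)$, we obtain \eqref{e.trans}.

\medskip\noindent{\bf Case 2: $\Delta>\ell^8$.}
Take $\tau=\ell^5$. A jump lands on a given vertex with conditional probability at most $\ell/\Delta\le\ell^{-7}$. So the probability that $k$ of the first $3\tau$ jumps of a particle land there is at most $(3\ell^{-2})^k$. A holding time exceeds $20\ell^2$ with probability at most $n^{-20}$. We may therefore require in $\cR_I$ that no particle spends more than $20k\ell^2\le\tau/(4k)$ units of time at any one vertex.

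Let $P_u$ be the set of particles that visit $u$ during $I$, and let $P'_u$ be the set of those that visit a neighbor of $u$. Then $|P_u|\le4\tau$ and $|P'_u|\le4\tau\Delta$. Put $m:=\lceil\Delta/(8\ell\tau)\rceil\ge k$ and
\[
w_I(T):=\sum_{u\in V}\Bigl(1_{T\subset P_u}+\binom mk^{-1}1_{T\subset P'_u}\Bigr).
\]
The total weight is at most $n\bigl((4\tau)^k+(4e\tau\Delta/m)^k\bigr)\le n\,(\ell^{O(1)})^k$.

Suppose that $\|X\|_I<1$. Each vertex $u$ is visited by fewer than $k$ particles of $X$, so it is free for at least three quarters of $I$. Call a vertex {\bf still} if it is free throughout $I$. Fewer than $m$ particles of $X$ visit the neighbors of $u$, and each visits at most $4\tau$ vertices. As $u$ has degree at least $\Delta/\ell$, it has at least $\Delta/(2\ell)$ still neighbors. Let $f(u)$ be the average of $h(v,s)$ over these neighbors. When $u$ is free at time $t$, Jensen's inequality and \eqref{e.drift} give
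\[
\bigl(h(u,t)-f(u)\bigr)^2\le 4\ell\,D(u,t)+\frac{4\ell\tau}{\Delta}\sum_{v\sim u}D(\{v\}).
\]
Hence
\begin{equation}\label{e.close}
\int_I\ \sum_{u\text{ free}}\bigl(h(u,t)-f(u)\bigr)^2\,dt\le 8\ell\tau^2D(V).
\end{equation}
Both ends of any edge are free for at least half of $I$. Averaging over those times and using \eqref{e.close}, we get $\cE(f)\le\ell^{O(1)}D(V)$. Also, \eqref{e.close} gives a time $t\in I$ at which $|h(u,t)-f(u)|\le\sqrt{8\ell\tau D(V)}$ for every free $u$. Now \eqref{e.trans} follows from $\osc h(\cdot,s)\le\osc h(\cdot,t)$, $(\osc f)^2\le R\,\cE(f)$ and $R\ge1$.
\end{proof}

\section{Arcs}\label{s.arcs}

The goal of this section is to show that any four steps of the permutation induced on a moderately large set are nearly uniform. With $\gamma$ and $\tau$ from Lemma~\ref{l.trans}, set
\begin{equation}\label{e.par}
K:=\ell^{\gamma+2},\qquad \eps:=K^{-6},\qquad J:=\lceil \ell^\gamma R/\eps^2\rceil,\qquad \beta:=2J\tau .
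\end{equation}
Then $\beta\le R\,\ell^{O(1)}$ and $2J\le n^3$. It suffices to prove Theorem~\ref{t.main} for this $\beta$, since later rings can be conditioned on and absorbed into $\sigma$. Divide $[0,\beta]$ into two {\bf halves}, each made of $J$ windows. Write $\rho:=\sigma\circ\pi_\beta$, and identify each vertex with the particle that starts there.

For $S\subset V$ and $a\in S$, let
\[
\arc_S(a):=\{a,\rho(a),\dots,\rho^{m-1}(a)\},
\]
where $m\ge1$ is least with $\rho^m(a)\in S$. We say that this arc {\bf ends at} $\rho_S(a)$, although that point is not counted in it. Let $H(S)$ be the union of the cycles of $\rho$ that miss $S$. For $B\subset S$, put
\[
X(S,B):=H(S)\cup\bigcup_{a\in B}\arc_S(a).
\]

\begin{lemma}\label{l.next}
Fix a half $\Lambda$ and sets $B\subsetneq S\subset V$. Let $\cG$ be generated by the set $X(S,B)$, the trajectories of its particles, and all the rings outside $\Lambda$. On the event that $X(S,B)$ is transparent in every window of $\Lambda$,
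\[
\Bigl|\P\bigl[\rho_S(a)=b\bigm|\cG\bigr]-\frac1{|S\setminus B|}\Bigr|\le\eps
\]
for all $a\in S\setminus B$ and $b\in S\setminus\rho_S(B)$.
\end{lemma}

\begin{proof}
Fix a possible value $X$ of $X(S,B)$, and let $W:=V\setminus(S\cup X)$. Let $\cF$ be generated by the trajectories of $X$ and the rings outside $\Lambda$. The event $\{X(S,B)=X\}$ is the intersection of two events. The first says that $X$ consists of the arcs from $B$ and some cycles missing $S$; it belongs to $\cF$, and we assume that it holds. The second, $\mathcal N$, says that no cycle of $\rho$ is contained in $W$.

Regard $\rho$ as the matrix with entries $1_{\rho(x)=y}$, and let $P:=\E[\rho\mid\cF]$. Given $\cF$, the matrix $\rho$ is a limit in law of products of independent factors. Each factor is either a fixed permutation or has the form $\mathrm{Id}+\xi\,(\theta-\mathrm{Id})$, where $\theta$ is a transposition and $\xi\in\{0,1\}$ is random. Since $\theta-\mathrm{Id}$ has rank one, every minor of such a factor is affine in $\xi$. By the Cauchy--Binet formula, the conditional expectation of each minor of $\rho$ is the corresponding minor of $P$. The same then holds for linear combinations of minors. We apply this to
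\begin{align*}
\det(\mathrm{Id}-\rho_{WW})&=1_{\mathcal N},\\
\det\begin{pmatrix}\mathrm{Id}-\rho_{WW}&\rho_{Wb}\\-\rho_{aW}&\rho_{ab}\end{pmatrix}&=1_{\mathcal N}\,1_{\rho_S(a)=b},
\end{align*}
where double subscripts denote submatrices. To check these identities, note that the rows indexed by a cycle in $W$ sum to zero, while on $\mathcal N$ the matrix $\rho_{WW}$ is nilpotent. It follows that $\mathrm{Id}-P_{WW}$ is invertible whenever $\P[\mathcal N\mid\cF]>0$, and that on $\{X(S,B)=X\}$,
\begin{equation}\label{e.hit}
\P\bigl[\rho_S(a)=b\bigm|\cG\bigr]=P_{ab}+P_{aW}(\mathrm{Id}-P_{WW})^{-1}P_{Wb}.
\end{equation}

The permutation $\rho$ maps $V\setminus X=W\cup(S\setminus B)$ onto $W\cup(S\setminus\rho_S(B))$. On the latter set define $g$ by $g=(\mathrm{Id}-P_{WW})^{-1}P_{Wb}$ on $W$, by $g(b)=1$, and by $g=0$ elsewhere. Then $Pg=g$ on $W$, and $Pg(a)$ is the right side of \eqref{e.hit}.

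For $t\in\Lambda$ and $u$ free at time $t$, let $h(u,t):=\E[g(\rho(z))\mid\cF]$, where $z$ is the particle at $u$ at time $t$. This function is caloric. Given $\cF$, the motion outside $\Lambda$ is deterministic. Hence the values of $h$ at the start of $\Lambda$ are a rearrangement of the values of $Pg$ on $V\setminus X$, and those at the end of $\Lambda$ are a rearrangement of the values of $g$. The terms indexed by $W$ cancel in \eqref{e.diss}, and we find
\[
\sum_{a\in S\setminus B}Pg(a)=1,\qquad \int_\Lambda\sum_u D(u,t)\,dt=1-\sum_{a\in S\setminus B}Pg(a)^2\le1 .
\]
So some window of $\Lambda$ has $D(V)\le1/J$. By transparency, the oscillation of $h$ at the start of that window is at most $\sqrt{\ell^\gamma R/J}\le\eps$. The same is then true at the start of $\Lambda$. Thus the numbers $Pg(a)$, $a\in S\setminus B$, sum to $1$ and differ from each other by at most $\eps$.
\end{proof}

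It remains to show that the hypothesis of this lemma usually holds.

\begin{lemma}\label{l.thin}
Let $S\subset V$ satisfy $|S|\ge K$. With probability at least $1-n^{-5}$, the set $X(S,B)$ is transparent in every window, for every $B\subset S$ with $|B|\le3$.
\end{lemma}

The idea is as follows. If a set $T$ consists of obstacles and we mark it, then almost all the arcs from $T$ end in $T$. Lemma~\ref{l.next} says that this is very unlikely, but only when the other obstacles are transparent. To avoid circularity, we add the obstacles one particle at a time, and test the first cluster that appears. A cluster seen in one half is tested with the randomness of the other half.

\begin{proof}
Fix sets $V=S_0\supset S_1\supset\dots\supset S_m=S$, each obtained from the previous one by deleting a vertex. If $v$ is the vertex deleted from $S_i$, then $H(S_{i+1})$ is either $H(S_i)$ or $H(S_i)\cup\arc_{S_i}(v)$. We can therefore build $X(S,B)$ from the empty set $H(V)$ by adding one particle at a time, following each arc in order. Every set $X$ reached in this way has the following form, for some $i$. It is the union of $H(S_i)$ and initial segments of at most three $S_i$-arcs, and the particle $x$ added last is the last point of one of these segments.

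Suppose that all the events $\cR_I$ hold but that the conclusion fails for some $B$. By Lemma~\ref{l.trans}, there is a first set $X$ in this construction with $\|X\|_I\ge1$ for some window $I$. By the same lemma, every subset of $X\setminus\{x\}$ is transparent in every window. Let $\Lambda$ be the half that does not contain $I$.

For a particle $y$, put $y^*:=y$ if $I$ is in the first half, and $y^*:=\rho(y)$ if $I$ is in the second half. Write $w_I(T)=w^*_I(T^*)$. In both cases the function $w_I^*$ is determined by the rings outside $\Lambda$.

Let $T\subset X$ have $k$ elements, and set $S':=S_i\cup T^*$. We claim that the following event occurs.
\begin{quote}
$\mathcal A(i,T^*)$: there is a set $B'\subset T^*$ of size $k-4$ such that $\rho_{S'}(B')\subset T^*$, and $X(S',B'')$ is transparent in every window of $\Lambda$ for every $B''\subset B'$.
\end{quote}
Indeed, $H(S')\subset H(S_i)\subset X\setminus\{x\}$. If $y\in T$ lies in $H(S_i)$, then $\arc_{S'}(y^*)$ stays in the cycle of $y$, and so it ends in $T^*$. Suppose instead that $y\in T$ lies on one of the segments, and is followed on that segment by another point $y'\in T$ with $y'\ne x$. Then $\arc_{S'}(y^*)$ is contained in the part of the segment from $y$ to $y'$, which avoids $x$, and again it ends in $T^*$. At most four points of $T$ belong to neither case: the last point of $T$ on each segment, and the one preceding $x$. This proves the claim. Consequently,
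\begin{equation}\label{e.wit}
\sum_{T^*}w^*_I(T^*)\,1_{\mathcal A(i,T^*)}\ge1 .
\end{equation}

Now fix $i$, $I$ and $T^*$, and condition on the rings outside $\Lambda$. For a given $B'$, reveal the arcs from its points one after another. As long as the set revealed so far is transparent in the windows of $\Lambda$, Lemma~\ref{l.next} shows that the next arc ends in $T^*$ with conditional probability at most
\[
k\bigl((K-k)^{-1}+\eps\bigr)\le3k/K .
\]
So $\mathcal A(i,T^*)$ has conditional probability at most $k^4(3k/K)^{k-4}$. Apply Markov's inequality to \eqref{e.wit}, and sum over $i$ and $I$. The probability that the conclusion of the lemma fails is at most
\[
2J\,n^{-10}+2J\,n^2\,\ell^{\gamma k}\,k^4\,(3k/K)^{k-4}\le n^{-7}+n^5\,\ell^{O(1)}\,(4/\ell)^k .
\]
This is less than $n^{-5}$ for large $n$.
\end{proof}

\begin{corollary}\label{c.four}
Let $|S|\ge K$ and $j\le4$. Let $a_1,\dots,a_j$ be distinct points of $S$, and let $b_1,\dots,b_j$ be distinct points of $S$. Then
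\[
\P\bigl[\rho_S(a_i)=b_i\text{ for }i=1,\dots,j\bigr]=\frac1{|S|\,(|S|-1)\cdots(|S|-j+1)}+O(\eps).
\]
\end{corollary}

\begin{proof}
Reveal the arcs from $a_1,\dots,a_j$ in turn. Apply Lemma~\ref{l.next} at each step, and use Lemma~\ref{l.thin} to verify its hypothesis.
\end{proof}

\section{Trapping}\label{s.trap}

We now prove the lower bound. The permutation $\sigma$ will be built by sweeping through the vertices in the order of their electrical potential. Before time $R(x,y)$, the particles move too little in potential for the cycle of $x$ to keep ahead of the sweep.

\begin{proof}[Proof of Theorem~\ref{t.lower}]
Write $r:=\beta/R(x,y)$ and $\lambda:=r^{-1/2}$. Let $f:V\to[0,1]$ be the potential with $f(x)=0$, $f(y)=1$ and $\cE(f)=1/R(x,y)$. Put
\[
Q:=\sum_{v\in V}\bigl(f(\pi_\beta(v))-f(v)\bigr)^2 .
\]
The spectral theorem for the walk of one particle gives $\E Q\le2\beta\,\cE(f)=2r$.

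We construct a random $\sigma$, independent of $\pi_\beta$. Take two copies of each vertex $u$, an {\bf input} and an {\bf output}. Let a parameter $t$ increase from $0$ to $1$, and let both copies of $u$ become {\bf active} at $t=f(u)$. For $t<1$, each pair consisting of an unmatched active input $u$ and an unmatched active output $v$ is matched at rate $\lambda$, and we then set $\sigma(u):=v$. At $t=1$, match what remains by a fixed rule.

Condition on $\pi_\beta$. Draw an arrow from each output $v$ to the input $\pi_\beta(v)$, and from each matched input to its partner. The arrows form cycles and paths. Each path runs from an unmatched output, its {\bf tail}, to an unmatched input, its {\bf head}. Follow the path containing the output $x$. It closes into a cycle at rate $\lambda$ whenever its head and tail are both active. If it closes before $t=1$, then the cycle of $x$ in $\sigma\circ\pi_\beta$ does not contain $y$, since $y$ is not yet active.

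We estimate the total time during which this path is open and its head is inactive. The initial head $\pi_\beta(x)$ is inactive for time $f(\pi_\beta(x))\le\sqrt Q$. Later, the head changes only by being matched to the tail of another path. Suppose that this happens at time $t$ and that the new head $\pi_\beta(v)$ is inactive. The output $v$ has been matched, so
\[
f(v)\le t<f(\pi_\beta(v)).
\]
For each $v$, such a change occurs at rate at most $\lambda$, because the path with head $\pi_\beta(v)$ has only one tail. It is followed by an inactive period of length $f(\pi_\beta(v))-t$. These periods therefore have expected total length at most
\[
\frac\lambda2\sum_v\bigl(f(\pi_\beta(v))-f(v)\bigr)_+^2 .
\]
The initial tail $x$ is active from the start. The same argument bounds the inactive time of the tail by the corresponding sum of squared negative parts.

Averaging over $\pi_\beta$, the expected time during which the path is open and has an inactive end is at most $\sqrt{2r}+\lambda r$. The probability that the path stays open while both ends are active for a total time $1/2$ is at most $e^{-\lambda/2}$. So the probability that it has not closed before $t=1$ is at most
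\[
2\bigl(\sqrt{2r}+\lambda r\bigr)+e^{-\lambda/2}\le6\sqrt r .
\]
Since $\sigma$ is independent of $\pi_\beta$, some fixed value of $\sigma$ satisfies the same bound.
\end{proof}

\section{Conclusion}\label{s.conc}

We return to the setting of Section~\ref{s.arcs}. To prove Theorem~\ref{t.main}, we show that the law of $\rho_A$ is nearly invariant under every transposition of $A$. Two facts are used. The first is that one more edge transposition is hardly noticeable.

\begin{lemma}\label{l.ent}
For a uniformly chosen edge $uv$, the mean total variation distance between the laws of $\rho$ and $\rho\circ(u\,v)$ is at most $\eps$.
\end{lemma}

\begin{proof}
Let $\mu_t$ be the law of $\pi_t$, and let $\mu_t^{uv}$ be the law of $\pi_t\circ(u\,v)$. The entropy of $\mu_t$ has time derivative
\[
\Delta^{-1}\sum_{uv\in E}\operatorname{KL}\bigl(\mu_t\,\big\|\,\mu_t^{uv}\bigr).
\]
This expression is a convex function of $\mu_t$, and is unchanged by left translation. Since $\mu_{t+s}$ is a mixture of left translates of $\mu_t$, the derivative is nonincreasing in $t$. At time $\beta$ it is therefore at most $\beta^{-1}\log n!\le n\ell/\beta$. We have $|E|\ge n\Delta/(2\ell)$, so Pinsker's inequality bounds the mean squared distance by $\ell^2/\beta\le\eps^2$. Composing with $\sigma$ on the left does not change the distance.
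\end{proof}

The second fact, which comes from Corollary~\ref{c.four}, is that the two ends of a random edge fall on the arcs like two independent points.

\begin{proof}[Proof of Theorem~\ref{t.main}]
We may assume that $|A|\ge2$. Fix distinct $a,b\in A$ and a function $F$ from the permutations of $A$ to $[0,1]$. Put
\[
\Phi:=F(\rho_A)-F\bigl(\rho_A\circ(a\,b)\bigr).
\]
Let $S$ consist of $A$ together with each other vertex, independently, with probability $p:=2K/n$. Then $K\le|S|\le4K$ with probability $1-O(\eps)$.

For $u,v\in V$, let $\mathcal B_{uv}$ be the event that $u\in\arc_S(a)$ and $v\in\arc_S(b)$. On this event, replacing $\rho$ by $\rho\circ(u\,v)$ exchanges the continuations of the two arcs after $u$ and $v$. This preserves $\mathcal B_{uv}$, and replaces $\rho_A$ by $\rho_A\circ(a\,b)$. Let $U$ be the average of $1_{\mathcal B_{uv}}$ over all oriented edges $(u,v)$. Lemma~\ref{l.ent} gives
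\begin{equation}\label{e.U}
\bigl|\E[U\Phi]\bigr|\le\eps .
\end{equation}

Let $U'$ be the average of $1_{\mathcal B_{uv}}$ over all $(u,v)\in V^2$. We claim that
\begin{equation}\label{e.UU}
\E\bigl[(U-U')^2\bigr]=O(\eps).
\end{equation}
Condition on $S$, with $K\le|S|\le4K$. Each of $\E[U^2]$, $\E[UU']$ and $\E[U'^2]$ is the probability of $\mathcal B_{uv}\cap\mathcal B_{u'v'}$, where $(u,v)$ and $(u',v')$ are independent, and each is a uniform oriented edge or a uniform pair. Except with probability $O(K\ell/n)$, the four points are distinct and lie outside $S$. Fix such points, and let $S^+:=S\cup\{u,u',v,v'\}$. The event $\mathcal B_{uv}\cap\mathcal B_{u'v'}$ is the disjoint union of the event that $\rho_{S^+}$ maps
\[
a\mapsto u\mapsto u',\qquad b\mapsto v\mapsto v',
\]
and the three events obtained by exchanging $u$ with $u'$, or $v$ with $v'$, or both. By Corollary~\ref{c.four}, its probability is a function of $|S|$ alone, up to an error $O(\eps)$. So the three expectations agree up to $O(\eps)$, which proves \eqref{e.UU}.

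Next, $U'=|\arc_S(a)|\,|\arc_S(b)|/n^2$. Let $m_a:=|\arc_A(a)|$ and $m_b:=|\arc_A(b)|$. Given $\rho$, the lengths of $\arc_S(a)$ and $\arc_S(b)$ are independent geometric variables with parameter $p$, truncated at $m_a$ and $m_b$. Hence
\[
4K^2\,\E[U'\mid\rho]=\bigl(1-(1-p)^{m_a}\bigr)\bigl(1-(1-p)^{m_b}\bigr).
\]
By Corollary~\ref{c.four},
\[
\E\bigl[(1-p)^{m_a}\bigr]\le\P\bigl[\rho_S(a)\in A\bigr]=O(\ell/K),
\]
and the same holds for $b$. Since $\Phi$ is a function of $\rho$ and $|\Phi|\le1$, we deduce from \eqref{e.U} and \eqref{e.UU} that
\[
|\E\Phi|\le4K^2\,\bigl|\E[U'\Phi]\bigr|+O(\ell/K)=O\bigl(K^2\sqrt\eps+\ell/K\bigr)=O(\ell^{-3}).
\]

Thus multiplying $\rho_A$ on the right by any transposition changes its law by $O(\ell^{-3})$ in total variation. Every permutation of $A$ is a product of fewer than $\ell$ transpositions, so multiplying by any fixed permutation changes the law by $O(\ell^{-2})$. Averaging over a uniformly chosen permutation of $A$ completes the proof.
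\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.PD}]
Fix $j$, and let $A$ consist of $j$ distinct vertices chosen uniformly, independently of $\rho$. The partition of $A$ by the cycles of $\rho$ is the cycle partition of $\rho_A$. By Theorem~\ref{t.main}, it converges in law to the cycle partition of a uniform permutation of $j$ points. These are the sampling laws of $PD(1)$. By Kingman's continuity theorem \cite[Section~2.2]{Pit}, their convergence for every $j$ is equivalent to the convergence in law of the sorted normalized cycle lengths to $PD(1)$.
\end{proof}

\end{document}
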